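\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\def\R{\mathbb{R}}
\def\P{\mathcal{P}}
\def\eps{\varepsilon}
\def\nn{\mathbf{n}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The sharp exponent for $L^1$ half-space discrepancy in convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\ge3$, and let $\Delta(\sigma,r)$ be the discrepancy of $N$ points in a convex body $B\subset\R^d$ with respect to the half-space $x\cdot\sigma\le r$. We show that in every $B$ the points can be chosen so that
\[
\sup_{r\ge0}\int_{\Sigma_{d-1}}|\Delta(\sigma,r)|\,d\sigma\le c_BN^{1/2-1/d}(\log N)^{3/2},
\]
and that in the unit ball no choice improves on the exponent $\frac12-\frac1d$. Thus the logarithmic bound of Chen and Travaglini for the cube gives way, for general convex bodies, to an explicit power of $N$. The lower bound combines a new decoupling inequality for the solid paraboloid with the Kakeya maximal inequality, a proof of which has recently been announced in all dimensions.
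\end{abstract}

\maketitle

\section{Introduction}

Roth asked how evenly points can be spread in a disc if they are tested against all its segments. To state the problem in general, let $\P$ be a set of $N$ points in a convex body $B\subset\R^d$. For a unit vector $\sigma\in\Sigma_{d-1}$ and $r\in\R$, put $S_{\sigma,r}=\{x\in B:x\cdot\sigma\le r\}$ and\footnote{Bars around a set denote its volume. The notation $A\lesssim A'$ means $A\le cA'$, where $c$ may depend on the dimension and on parameters that have been fixed. We write $e(t)=e^{2\pi it}$, and the \emph{spectrum} of a function is the support of its Fourier transform.}
\[
\Delta(\sigma,r)=\operatorname{card}(\P\cap S_{\sigma,r})-N|B|^{-1}|S_{\sigma,r}|.
\]
Beck \cite{Be} proved that the supremum of $|\Delta|$ cannot stay bounded in the disc. By the work of Alexander \cite{A1,A2} and Matou\v{s}ek \cite{M}, its least possible order in the ball is $N^{1/2-1/(2d)}$, and the same is true of the $L^2$ norm.

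The $L^1$ norm can be far smaller. Beck and Chen \cite{BC} found, in every planar convex body, points for which the mean of $|\Delta|$ over $\sigma$ and $r$ is $O((\log N)^2)$. Chen and Travaglini \cite{CT} considered, in every dimension, the larger quantity
\begin{equation}\label{L}
L(\P)=\sup_{r\ge0}\int_{\Sigma_{d-1}}|\Delta(\sigma,r)|\,d\sigma,
\end{equation}
and showed that a suitable lattice in the cube $[-1,1]^d$ has $L(\P)\lesssim(\log N)^d$. Their construction has since been applied to sliced Wasserstein distances \cite{NS}.

These results leave two questions. What happens for an arbitrary convex body when $d\ge3$? And can one prove lower bounds in $L^1$, where the usual mean square methods are not available? We determine the exponent of $N$ in \eqref{L} for the worst convex body, in every dimension $d\ge3$.

\section{Main Results}

Our upper bound needs no assumption on the boundary, and allows the supremum to be taken inside the integral.

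\begin{theorem}\label{T1}
Let $d\ge3$ and $N\ge2$. Every convex body $B\subset\R^d$ contains a set $\P$ of $N$ points such that
\[
\int_{\Sigma_{d-1}}\sup_{r\in\R}|\Delta(\sigma,r)|\,d\sigma\le c_BN^{1/2-1/d}(\log N)^{3/2}.
\]
\end{theorem}

Our main result is that the exponent is best possible.

\begin{theorem}\label{T2}
Let $d\ge3$ and $\eps>0$. Every set $\P$ of $N$ points in the unit ball of $\R^d$, centred at the origin, satisfies
\[
L(\P)\ge c_{d,\eps}N^{1/2-1/d-\eps}.
\]
\end{theorem}

The proof uses one deep result from elsewhere, the \emph{Kakeya maximal inequality}. If $g^*_\delta(\omega)$ is the supremum of the means of $|g|$ over tubes of length $1$, radius $\delta$ and direction $\omega$, it states that for every $\eps>0$
\begin{equation}\label{K}
\|g^*_\delta\|_{L^d(\Sigma_{d-1})}\le c_{d,\eps}\delta^{-\eps}\|g\|_{L^d(\R^d)}.
\end{equation}
This is a known consequence of Sogge's local smoothing conjecture; see \cite{So,T}. A proof of that conjecture in all dimensions is given in the recent preprint \cite{O}, and is presented in \cite{W}. For $d\ge4$, Theorem~\ref{T2} rests on this work through \eqref{K}. For $d=3$, the only consequence of \eqref{K} that we need, the estimate \eqref{nik} for light rays, is already in \cite{MSS}.

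\begin{remarks}
(1) The exponent vanishes at $d=2$, in agreement with \cite{BC}. For $d\ge3$, the quantity $N^{1/2-1/d}$ is the square root of the number of cells of volume $|B|/N$ that meet both the boundary and a typical hyperplane.

(2) Theorem~\ref{T2} concerns \eqref{L}. We do not determine the exponent for the smaller mean over both $\sigma$ and $r$.
\end{remarks}

The difficulty in Theorem~\ref{T2} is to show that the points in the interior cannot cancel the fluctuations created near the boundary. We deduce this from an inequality for the solid light cone. Put $n=d-1$, denote points of $\R^{n+1}$ by $X=(x,t)$ and frequencies by $(k,\xi)$. Here and below, $R\ge2$ is large, $K\ge1$ is fixed, and $A\lessapprox A'$ means that $A\le c_\eps R^\eps A'$ for every $\eps>0$.

\begin{theorem}\label{T3}
Let $b(k,w)$ be smooth and supported where $K^{-1}\le|k|\le K$ and $|w|\le K$. Put
\[
\mathcal BF(y)=\iint\widehat F(k,\xi)\,b(k,R(\xi-|k|))\,e(k\cdot y)\,dk\,d\xi,\qquad y\in\R^n.
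\]
If $F\in L^1(\R^{n+1})$ has spectrum in $\{K^{-1}\le\xi\le K,\ |k|\le\xi+K/R\}$, then
\[
R\,\|\mathcal BF\|_{L^1(\R^n)}\lessapprox\|F\|_{L^1(\R^{n+1})}.
\]
The constants depend on $b$ only through $K$ and bounds for its derivatives.
\end{theorem}

Note that $\widehat F$ is arbitrary inside the cone. The closest work known to us is that of Bampouras and Perfekt \cite{BP}, who study weighted inequalities for functions with spectrum in a convex set, and relate the case of the ball to the restriction and Kakeya conjectures. We borrow the broad--narrow method of Bourgain and Guth \cite{BG}, Guth's iteration of the Loomis--Whitney inequality \cite{G}, and the passage from paraboloids to cones used in \cite{PS,BD}. To these we add multipliers, obtained by duality in the spirit of \cite{HL}, which remove the large values of $F$ without changing $\widehat F$ near the boundary.

Section~\ref{S3} proves Theorem~\ref{T1}. After some preparation in Section~\ref{S4}, we treat the paraboloid in Section~\ref{S5} and prove Theorem~\ref{T3} in Section~\ref{S6}. Theorem~\ref{T2} is deduced in Section~\ref{S7}.

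\section{Dyadic Cubes and Kronecker Points}\label{S3}

We may suppose that $B=MB_0$, where $M=N^{1/d}$ and $B_0$ has volume $1$ and contains the origin in its interior. Constants in this section may depend on $B_0$.

\begin{lemma}\label{count}
There is a function $W\ge1$ with $\int_{\Sigma_{d-1}}W\lesssim\log N$ and the following property. In a grid of side $2^k$, where $1\le2^k\lesssim M$, a hyperplane with normal $\sigma$ meets $O((M/2^k)^{d-2}W(\sigma)^2)$ of the cubes within distance $2^{k+1}\sqrt d$ of $\partial B$.
\end{lemma}

\begin{proof}
Let $H$ be the support function of $B_0$, and let $w(\sigma,h)$ be the diameter of the cap $\{x\in B_0:x\cdot\sigma\ge H(\sigma)-h\}$. A point of the cap satisfies $\beta x\cdot e\le H(\sigma+\beta e)-H(\sigma)+h$ for all $\beta>0$ and $e\in\R^d$. Hence
\[
w(\sigma,h)\le\beta^{-1}\sum_{i=1}^d\bigl(H(\sigma+\beta e_i)+H(\sigma-\beta e_i)-2H(\sigma)+2h\bigr).
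\]
As $H$ is convex and Lipschitz, the second differences have integral $O(\beta^2)$ over the shell $1\le|\sigma|\le2$. Taking $\beta=\sqrt h$ and using homogeneity gives $\int_{\Sigma_{d-1}}w(\sigma,h)\,d\sigma\lesssim\sqrt h$. Define
\[
W(\sigma)=1+\sum_hh^{-1/2}\bigl(w(\sigma,h)+w(-\sigma,h)\bigr),
\]
summing over dyadic $h\in[1/M,1]$.

Let $A(r)$ be the area of the section $B_0\cap\{x\cdot\sigma=r\}$, and let $h$ be the distance from $r$ to the nearer end of the support of $A$. Since $d-1\ge2$, we have $A(r)\lesssim W^2\max(h,1/M)$. By Brunn's theorem $A^{1/(d-1)}$ is concave on its support, so $|A'(r)|\le(d-1)A(r)/h$. Thus $A$ varies by $O(W^2u)$ on any interval of length $u\ge1/M$.

Take $u=2^k/M$, which we may assume small. It follows that each section of $(1+Cu)B_0\setminus(1-Cu)B_0$ normal to $\sigma$ has area $O(W^2u)$. After scaling by $1/M$, each cube to be counted has a neighbourhood inside this shell which meets the hyperplane in area $\gtrsim u^{d-1}$. These neighbourhoods have bounded overlap.
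\end{proof}

Put $N_k=2^{kd}$. For $\alpha,u\in[0,1)^d$, consider the points $u+j\alpha$ modulo $1$, where $1\le j\le N_k$. Let $U_k(\sigma,\alpha)$ be the supremum, over $u$ and over half-spaces with normal $\sigma$, of the absolute value of their discrepancy in $[0,1)^d$. The next estimate follows \cite{Sc} and \cite{BCT}.

\begin{lemma}\label{kron}
Uniformly in $\sigma$, we have $\int U_k(\sigma,\alpha)\,d\alpha\lesssim(k+1)^{d+1}$.
\end{lemma}

\begin{proof}
Move all the inequalities defining the cut cube inwards or outwards by $1/N_k$, obtaining polytopes $P^\pm$, and smooth their indicator functions at this scale. The Poisson formula gives
\[
U_k\lesssim1+\sum_{0\ne m\in\mathbb Z^d}(1+|m|/N_k)^{-d-1}\sup_{P^\pm}|\widehat{1_{P^\pm}}(m)|\,\min(N_k,\|m\cdot\alpha\|^{-1}),
\]
where $\|\cdot\|$ is the distance to the nearest integer. The minimum has mean $O(k+1)$ in $\alpha$.

Repeated use of the divergence theorem bounds $|\widehat{1_{P^\pm}}(m)|$ by a constant times a sum of products $\prod_{i=1}^d(1+|m\cdot f_i|)^{-1}$. Here $(f_i)$ is an orthonormal basis adapted to a flag of faces, and these bases belong to a set of bounded size depending only on $\sigma$. Each product contributes $O((k+1)^d)$ to the weighted sum over $m$.
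\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Position a dyadic grid so that $B$ lies in one cube of side $O(M)$, and choose $\alpha$ uniformly at random. In each maximal dyadic cube of side $2^k\ge1$ contained in $B$, place a scaled copy of the $N_k$ points above, with an independent uniform shift $u$.

The rest of $B$ has integer volume. For $k=0,1,\ldots$ in turn, and in each dyadic cube of side $2^k$ meeting $\partial B$, cut as many cells of volume $1$ as possible from the part of this remainder not yet used. Each cube leaves volume less than $1$, so each produces at most $2^d$ cells, and nothing is left at the end. Place an independent uniform point in each cell.

Given $\alpha$, the discrepancy $\Delta(\sigma,r)$ is a sum of independent centred variables, one for each cube or cell. Such a variable vanishes unless the hyperplane meets the corresponding dyadic cube, and is bounded by $U_k$ or by $1$. By monotonicity, the supremum over $r$ is determined to within $1$ by $N+1$ values of $r$. Hoeffding's inequality and Lemma~\ref{count} therefore give
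\[
\mathbb E\bigl(\sup_r|\Delta(\sigma,r)|\ \big|\ \alpha\bigr)\lesssim\sqrt{\log N}\,W(\sigma)\sum_{k\ge0}(M/2^k)^{(d-2)/2}(1+U_k(\sigma,\alpha)).
\]
Integrate over $\alpha$ and $\sigma$. By Lemma~\ref{kron} the series converges, as $d\ge3$, and the result is $O(M^{(d-2)/2}(\log N)^{3/2})$.
\end{proof}

\section{Truncated Energy}\label{S4}

For a function $F$ and a positive weight $s$ on $\R^m$, write
\[
I(F,s)=\int_{\R^m}\min(|F|^2,s).
\]
Let $U$ be a parallelepiped centred at the origin, with polar $U^\circ$ and associated norm $\|\cdot\|$. We call $s$ \emph{moderate on $U$} if $s(x)\le K(1+\|x-y\|)^Ks(y)$ for all $x,y$.

Fix a Schwartz function with compact spectrum whose integer translates have sum $1$. Its affine images form a partition of unity $(\varphi_q)$, indexed by the translates $q$ of $U$ in a tiling. Let $x_q$ be the centre of $q$, and put $F_q=F\varphi_q$. The spectrum of $F_q$ lies within $O(U^\circ)$ of that of $F$. We also use Peetre's maximal function
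\[
F^*_J(x)=\sup_y|F(y)|(1+\|x-y\|)^{-J}.
\]

\begin{lemma}\label{loc}
Let $F\in L^2(\R^m)$, let $s,s'$ be moderate on $U$, and suppose that $|F|^2\le R^Ks$.

\emph{(a)} Suppose that $F$ has spectrum in a translate of $\Lambda U^\circ$, where $\Lambda\ge1$. If $|G|\le c_JF_J^*$ for every $J$, then $I(G,s)\lessapprox\Lambda^mI(F,s)$.

\emph{(b)} We have $\sum_qI(F_q,s(x_q))\lessapprox I(F,s)$.

\emph{(c)} Let $T$ be a linear operator with $|TG|\le\kappa*|G|$ for all $G$, where $\kappa$ is a positive measure with $\int(1+\|x\|)^J\,d\kappa\le c_J$ for every $J$. Then, for every $J$,
\[
I(TF,s')\lessapprox\sum_qI(TF_q,s'(x_q))+R^{-J}I(F,s).
\]
\end{lemma}

\begin{proof}
We may take $U$ to be the unit cube. If $A\le R^KA'$ and $J$ is large in terms of $\eps$ and $K$, then
\begin{equation}\label{E}
\int\min\bigl(A(1+\|x\|)^{-2J},A'(1+\|x\|)^K\bigr)\,dx\lesssim R^\eps\min(A,A').
\end{equation}
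This is clear if $A\le A'$. Otherwise, split the integral at $\|x\|=R^{K/2J}$. The same holds for sums over a lattice, and this gives (b).

For (a), let the supremum defining $F^*_J(x)$ be attained at $y$. Then $|F(y')|\le|F(y)|(1+\|y-y'\|)^J$ for all $y'$. Modulate $F$ to centre its spectrum, and write it as its convolution with a Schwartz function at scale $1/\Lambda$. This bounds the gradient near $y$ by $O(\Lambda|F(y)|)$, so $|F|\ge|F(y)|/2$ on a ball of radius $c/\Lambda$ about $y$. Consequently
\[
\min(F_J^*(x)^2,s(x))\lesssim\Lambda^m\int\min\bigl(|F(z)|^2(1+\|x-z\|)^{-2J},s(z)(1+\|x-z\|)^K\bigr)\,dz.
\]
Now integrate in $x$ and apply \eqref{E}.

For (c), split $TF(x)=\sum_qTF_q(x)$ according as $\|x-x_q\|\le R^\eps$ or not. The first part has $O(R^{m\eps})$ terms, for each of which $s'(x)\lesssim R^{K\eps}s'(x_q)$. The second has $L^2$ norm $O(R^{-J}\|F\|_2)$ for every $J$, and $\|F\|_2^2\le R^KI(F,s)$.
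\end{proof}

We often apply (a) with $G=\kappa*|F|$, and with $m=1$ on each line of a parallel family.

\section{The Case of the Paraboloid}\label{S5}

Let $m\ge1$. For $\xi=(\xi',\xi_m)\in\R^m$ and $v\in\R^{m-1}$, put
\[
h(\xi)=\xi_m-|\xi'|^2,\qquad\ell_v(\xi)=h(\xi)+|\xi'-v|^2.
\]
The function $\ell_v$ is affine, with gradient $\nn_v=(-2v,1)$. Fix a smooth function $\chi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $P_{v,r}$ be the Fourier multiplier $\chi(\ell_v/r^2)$. It is a convolution along $\nn_v$ at scale $r^{-2}$, and on the solid paraboloid $h\ge0$ it selects a cap of width $r$. The following result does not use \eqref{K}.

\begin{theorem}\label{T4}
Let $F\in L^2(\R^m)$ have spectrum in $\{|\xi|\le K,\ h\ge-K/R\}$. Let $V$ be a finite set in $\{|v|\le K\}$ with at most $K$ points in any ball of radius $R^{-1/2}$, and let $R^{-1/2}\le r\le KR^{-1/2}$. If $s_v\ge R^{-K}\|F\|_\infty^2$ are positive numbers with sum $s$, then
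\begin{equation}\label{dec}
\sum_{v\in V}I(P_{v,r}F,s_v)\lessapprox I(F,s).
\end{equation}
\end{theorem}

\begin{proof}
We use induction on $m$, including $m=1$ in the argument. Let $\eta$ be the infimum of the exponents $\eta'\ge0$ such that, for every $K$, \eqref{dec} holds with a constant $O(R^{\eta'})$. It is finite by Lemma~\ref{loc}(a). Fix small $\beta,\gamma>0$, and put
\[
\rho=R^{-\gamma},\qquad a=\rho^{1-\beta}.
\]
Below, $C$ and $C_1$ depend only on $m$. We shall prove that
\begin{equation}\label{boot}
\eta\le\max\{C_1\gamma,\ \eta-2\gamma\eta+(m+1)\beta\gamma\}.
\end{equation}
For sufficiently small $\beta$ and $\gamma$ this forces $\eta=0$. We may assume throughout that $R$ is large.

\smallskip
\textsc{Step 1. Large values are sparse.}
Apply Lemma~\ref{loc}(b),(c) with cubes of side $R$. After increasing $K$, we may suppose that $|F(x)|^2\le c_JR^Ks_v(1+|x|/R)^{-J}$ for all $v$ and $J$. The left side of \eqref{dec} is then $\lessapprox sR^m$. If $I(F,s)\ge\rho^{C_1}sR^m$, we obtain the first alternative in \eqref{boot}, so assume the contrary.

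Write $F=\sum_qF_q$, now using cubes of side $\rho^{-2}$. Call $q$ \emph{hot} if $\|F_q\|_\infty^2>s$, and let $H$ be the number of hot cubes. By Bernstein's inequality, each has $I(F_q,s)\gtrsim s$. Lemma~\ref{loc}(b) gives
\begin{equation}\label{hot}
Hs\lessapprox I(F,s),\qquad H\lessapprox\rho^{C_1}R^m.
\end{equation}
Let $\Theta$ be a maximal $\rho/10$-separated subset of $V$, and assign each $v\in V$ to a nearest $\theta\in\Theta$. Let $\bar s_\theta$ be the sum of the $s_v$ assigned to $\theta$, and put $P_\theta=P_{\theta,\rho}$.

\smallskip
\textsc{Step 2. The multipliers.}
For $\theta\in\Theta$, consider the open set
\[
\Gamma_\theta=\{\zeta\in\R^m:\nn_\theta\cdot\zeta>\max(20\rho|\zeta'|,\,8K^2/R)\},
\]
which is closed under addition. Let $\mathcal M_\theta$ be the cone of finite positive measures whose Fourier transforms vanish on $\pm\Gamma_\theta$. For each hot $q$, choose a continuous $f_q$ with values in $[0,1]$, equal to $1$ on the ball $B(x_q,\rho^{-3})$ and supported in its double. By weak$^*$ compactness, some $\lambda_\theta\in\mathcal M_\theta$ maximizes
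\[
\sum_{q\text{ hot}}\min\Bigl(1,\int f_q\,d\lambda\Bigr)-\frac{\|\lambda\|}{\log R}.
\]
Comparison with $\lambda=0$ shows that $\|\lambda_\theta\|\le H\log R$. Put
\[
\Theta(q)=\Bigl\{\theta:\int f_q\,d\lambda_\theta\ge1\Bigr\},\qquad f^\theta=\sum_{q\text{ hot},\ \theta\notin\Theta(q)}f_q.
\]
Comparison with $\lambda_\theta+t\lambda$, for small $t>0$, shows that $\int f^\theta\,d\lambda\le\|\lambda\|/\log R$ for all $\lambda\in\mathcal M_\theta$.

On real $C_0(\R^m)$, define the sublinear functional $p(f)=\inf_G\sup(f-\operatorname{Re}G)$, where $\widehat G$ runs over $C_c^\infty(\Gamma_\theta)$. Any linear functional dominated by $p$ is a measure in $\mathcal M_\theta$ of mass at most $1$. The Hahn--Banach theorem therefore gives $p(f^\theta)\le1/\log R$. Choose $G$ with $f^\theta-\operatorname{Re}G\le2/\log R$, and put
\[
M_\theta=\exp(-(K+m)(\log R)\,G).
\]
Then $|M_\theta|\lesssim1$ everywhere, and $M_\theta-1$ has spectrum in $\overline{\Gamma_\theta}$. Moreover,
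\begin{equation}\label{kill}
|M_\theta|\lesssim R^{-K-m}\text{ on }B(x_q,\rho^{-3})\quad\text{if $q$ is hot and }\theta\notin\Theta(q).
\end{equation}

Put $T_\theta=P_\theta M_\theta P_\theta$. A point of the spectrum of $T_\theta F-P_\theta^2F$ has the form $\xi+\zeta$, where $\zeta\in\overline{\Gamma_\theta}$, $h(\xi)\ge-K/R$, and both $\ell_\theta(\xi)$ and $\ell_\theta(\xi+\zeta)$ are at most $2\rho^2$. Hence $|\xi'-\theta|\le2\rho$ and $|\zeta'|\le\rho$, so
\[
h(\xi+\zeta)=h(\xi)+\nn_\theta\cdot\zeta-2(\xi'-\theta)\cdot\zeta'-|\zeta'|^2
\ge-K/R+\tfrac34\,\nn_\theta\cdot\zeta>2r^2.
\]
Thus $T_\theta F$ has spectrum in $\{h\ge-K/R,\ \ell_\theta\le2\rho^2\}$. Since $\ell_v\ge h$, we also have
\begin{equation}\label{same}
P_{v,r}T_\theta F=P_{v,r}P_\theta^2F=P_{v,r}F\quad\text{when $v$ is assigned to }\theta.
\end{equation}

\smallskip
\textsc{Step 3. Few cubes are broad.}
If $m=1$, then $\lambda_\theta$ has spectrum in an interval of length $O(1/R)$, so it has density $O(H(\log R)/R)$. By \eqref{hot}, every $\Theta(q)$ is empty when $C_1>3$.

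Let $m\ge2$. Call $\theta_1,\ldots,\theta_m$ \emph{transversal} if the matrix with columns $\nn_{\theta_j}$ has an inverse of norm at most $1/a$. Call a hot cube \emph{broad} if $\Theta(q)$ contains such a tuple, and \emph{narrow} otherwise. We claim that
\begin{equation}\label{broad}
\operatorname{card}\{\text{broad cubes}\}\lessapprox\rho^{-C}(H/R)^{m/(m-1)}.
\end{equation}
There are $O(\rho^{-C})$ tuples, so it suffices to consider one. Take its vectors $\nn_{\theta_j}$ as coordinate vectors. In these coordinates, $\lambda_j=\lambda_{\theta_j}$ has spectrum where $|\zeta_j|\lesssim\rho^\beta|\zeta|+1/R$.

Choose $w(t)\asymp(1+|t|)^{-2}$ with compact spectrum. Let $\lambda_{j,u}$ be the convolution of $\lambda_j$ with $\prod_iu^{-1}w(x_i/u)$, and put
\[
A(u)=\int\prod_{j=1}^m\lambda_{j,u}^{1/(m-1)}.
\]
Suppose that $u'=\rho^{-\beta}u\le R$. The spectrum of $\lambda_{j,u}$ lies in $|\zeta_j|\lesssim1/u'$. So $\lambda_{j,u}$ equals its convolution, in the variable $x_j$, with a Schwartz function at scale $u'$. On a cube $Q$ of side $u'$, it is therefore dominated by a function independent of $x_j$ whose mean over $Q$ is $O(\min_Q\lambda_{j,u'})$. The Loomis--Whitney inequality on each $Q$ gives $A(u)\lesssim A(u')$.

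After at most $1/(\beta\gamma)$ steps we pass from $1$ to some $u\in[\rho R,R]$. By H\"older's inequality,
\[
A(1)\lesssim A(u)\lesssim\bigl(u^{-1}H\log R\bigr)^{m/(m-1)}.
\]
If $\Theta(q)$ contains our tuple, then each $\lambda_j$ has mass at least $1$ within distance $O(\rho^{-4})$ of the image of $x_q$. The unit ball about that image thus contributes $\gtrsim\rho^C$ to $A(1)$. These balls are disjoint, and \eqref{broad} follows.

\smallskip
\textsc{Step 4. The main estimate.}
We show that
\begin{equation}\label{main}
\sum_\theta I(T_\theta F,\bar s_\theta)\lessapprox\rho^{-(m+1)\beta}I(F,s).
\end{equation}
By Lemma~\ref{loc}(c), it is enough to bound $\sum_q\sum_\theta I(T_\theta F_q,\bar s_\theta)$. Note that $h\ge-O(\rho^2)$ on the spectrum of $F_q$. There are four cases.

\textsc{Case A}. The cube $q$ is not hot. The multipliers $P_\theta$ have bounded overlap on the spectrum of $F_q$. Hence $\sum_\theta\|T_\theta F_q\|_2^2\lesssim\|F_q\|_2^2=I(F_q,s)$.

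\textsc{Case B}. The cube is hot and $\theta\notin\Theta(q)$. By \eqref{kill} and the rapid decay of $P_\theta F_q$ away from $q$, we have $\|T_\theta F_q\|_2^2\lesssim\bar s_\theta$. The total is $O(Hs)$.

\textsc{Case C}. The cube is broad. Rapid decay gives $I(T_\theta F_q,\bar s_\theta)\lessapprox\rho^{-2m}\bar s_\theta$. By \eqref{broad} and \eqref{hot}, the total is
\[
\lessapprox Hs\,\rho^{-C}(H/R^m)^{1/(m-1)}\lessapprox Hs,
\]
provided that $C_1$ is large enough.

\textsc{Case D}. The cube is narrow and $\theta\in\Theta(q)$. Select $m$ points of $\Theta(q)$ successively, each as far as possible from the affine span of its predecessors. They are not transversal, so the last distance is $O(a)$. Thus $\Theta(q)$ lies within $O(a)$ of an affine hyperplane in $\R^{m-1}$. After an affine symmetry of the paraboloid, this hyperplane is $v_1=0$.

Group the $\theta\in\Theta(q)$ about $a$-separated points $v$ of the hyperplane, with $|\theta-v|\lesssim a$. Let $s'_v$ be the sum of the $\bar s_\theta$ in a group. For a large constant $K'$, put $G_v=P_{v,K'a}F_q$, so that $P_\theta F_q=P_\theta G_v$ throughout the group. The operators $P_{v,K'a}$ act on the slices $x_1=\text{const}$. On each slice, $F_q$ has spectrum within $O(a^2)$ of the solid paraboloid in $\R^{m-1}$. The induction hypothesis, with $a^{-2}$ in place of $R$, gives
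\[
\sum_vI(G_v,s'_v)\lessapprox I(F_q,s).
\]
On the spectrum of $G_v$ we have $|\ell_\theta|\lesssim a^2$. So Lemma~\ref{loc}(a), along lines parallel to $\nn_\theta$, gives $I(T_\theta F_q,\bar s_\theta)\lessapprox(a/\rho)^2I(G_v,s'_v)$. Each group has $O((a/\rho)^{m-1})$ members, so $q$ contributes $\lessapprox\rho^{-(m+1)\beta}I(F_q,s)$.

Adding the four cases, and using Lemma~\ref{loc}(b) and \eqref{hot}, proves \eqref{main}.

\smallskip
\textsc{Step 5. Rescaling.}
After the change of frequency variables $\xi\mapsto((\xi'-\theta)/\rho,\ell_\theta(\xi)/\rho^2)$, the function $T_\theta F$ satisfies the hypotheses of the theorem, with $R\rho^2$ in place of $R$ and a larger $K$. By \eqref{same},
\[
\sum_{v\text{ assigned to }\theta}I(P_{v,r}F,s_v)\lessapprox(R\rho^2)^\eta I(T_\theta F,\bar s_\theta).
\]
Together with \eqref{main}, this gives \eqref{boot}.
\end{proof}

\section{The Case of the Cone}\label{S6}

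For $\omega\in\Sigma_{n-1}$ and $0<r<1$, put
\[
\|(x,t)\|_{\omega,r}=\max\bigl(|x\cdot\omega+t|,\ r|x^\perp|_\infty,\ r^2|x\cdot\omega|\bigr),
\]
where $x^\perp$ is the component orthogonal to $\omega$, written in an orthonormal basis. For $r=R^{-1/2}$, the unit ball is a plank of dimensions $1\times R^{1/2}\times\cdots\times R^{1/2}\times R$ along a light ray. The following lemma is our only use of \eqref{K}.

\begin{lemma}\label{plank}
For $\Lambda\ge1$, let $\mathcal N_\Lambda g(y)$ be the supremum over $\omega$ of the mean of $|g|$ on $\{X:\|X-(y,0)\|_{\omega,R^{-1/2}}\le\Lambda\}$. Then $\|\mathcal N_\Lambda g\|_{L^d(\R^n)}^d\lessapprox R^{-1}\|g\|_{L^d(\R^d)}^d$, uniformly in $\Lambda$.
\end{lemma}

\begin{proof}
By scaling, take $\Lambda=1$. We first show that
\begin{equation}\label{nik}
\int_{\R^n}\sup_\omega\Bigl(\frac1R\int_{|t|\le2R}\int_{|z|\le1}|g(y-t\omega+z,t)|\,dz\,dt\Bigr)^d\,dy\lessapprox R^{-1}\|g\|_d^d.
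\end{equation}
The range $|t|\le1$ is trivial. For a dyadic range $|t|\asymp R'$, restrict $y$ to a ball of radius $R'$, translate, and scale by $1/R'$. As in \cite{T}, the map $(x,t)\mapsto(x/t,1/t)$ sends lines through $(y,0)$ to lines of direction $(y,1)$, and it is bi-Lipschitz on the region concerned. By \eqref{K}, summed over the balls, the supremum of the means over this range has $L^d$ norm $\lessapprox(R')^{-1/d}\|g\|_d$. Summing with weights $R'/R$ gives \eqref{nik}.

At a fixed time, a plank is contained in a plate of dimensions $O(1)\times O(R^{1/2})\times\cdots\times O(R^{1/2})$ centred on the ray. Suppose, for instance, that $\omega_n$ is the largest coordinate of $\omega$ in absolute value. The mean over the plate is dominated by successive means over rectangles of size $O(1)\times O(R^{1/2})$ in the coordinate planes $(x_i,x_n)$, $i<n$. By C\'ordoba's planar theorem \cite{C}, the maximal function over plates has norm $\lessapprox1$ on $L^d(\R^n)$. Apply \eqref{nik} to this maximal function, taken at each time.
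\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Fix a large integer $j_0$, and put $\rho=R^{-1/(2j_0)}$ and $\mu=\rho^2$. It suffices to prove the theorem with a loss $\mu^{-C}$, where $C$ depends only on $d$, and for large $R$. Splitting $F$ into $O(1/\mu)$ pieces by smooth multipliers in $\xi$, we may suppose that $|\xi-\xi_0|\le\mu$ on its spectrum. Normalize so that $\|F\|_1=1$, whence $\|F\|_\infty\lesssim1$.

For $1\le j\le j_0$, choose a maximal $\rho^j$-separated set of directions, the \emph{nodes} of level $j$. Give each node of level $j+1$ a parent of level $j$ within distance $\rho^j$. For a node $\theta$ of level $j$, put $\ell_\theta=\xi-k\cdot\theta$. Let $Q_\theta$ be the multiplier $\chi(\ell_\theta/(K'\rho^{2j}))$, where $K'$ is a large constant, and write
\[
F_\theta=Q_\theta F,\qquad\|\cdot\|_\theta=\|\cdot\|_{\theta,\rho^j},\qquad U_\theta=\{X:\mu\|X\|_\theta\le1\}.
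\]
Then $F_{\theta'}=Q_{\theta'}F_\theta$ for each child $\theta'$ of $\theta$. Also $\|\cdot\|_\tau\lesssim\|\cdot\|_\theta$ for each descendant $\tau$ of $\theta$.

\smallskip
\textsc{Step 1. One generation.}
Suppose that the children $\theta'$ of $\theta$ carry weights $s_{\theta'}$, moderate on $U_\theta$ and bounded below by a fixed negative power of $R$. We claim that
\begin{equation}\label{step}
\sum_{\theta'}I(F_{\theta'},s_{\theta'})\lessapprox I\Bigl(F_\theta,\sum_{\theta'}s_{\theta'}\Bigr).
\end{equation}
By Lemma~\ref{loc}(b),(c) with $U=U_\theta$, we may replace $F_\theta$ by $G=F_\theta\varphi_q$, and the weights by constants. Use the frequency coordinates $\xi$, $\eta=k^\perp/\rho^j$ and $\zeta=\ell_\theta/\rho^{2j}$. The spectrum of $G$ is then bounded, and on it
\[
\xi=\xi_0+O(\mu),\qquad|\eta|^2\le2\xi_0\zeta+O(\mu).
\]
If $\theta'$ has component $\rho^ju$ orthogonal to $\theta$, then on this spectrum
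\[
\rho^{-2j}\ell_{\theta'}=\zeta-u\cdot\eta+\tfrac12\xi_0|u|^2+O(\mu).
\]
Apart from the error, the right side is $\ell_v(\eta/\sqrt{2\xi_0},\zeta)$ in the notation of Section~\ref{S5}, with $v=u\sqrt{\xi_0/2}$.

Apply Theorem~\ref{T4}, with $m=n$ and $1/\mu$ in place of $R$, on each slice where the variable dual to $\xi$ is constant. This gives
\[
\sum_{\theta'}I(P_{v,K''\rho}G,s_{\theta'})\lessapprox I\Bigl(G,\sum_{\theta'}s_{\theta'}\Bigr).
\]
If the constant $K''$ is large, then $Q_{\theta'}G=Q_{\theta'}P_{v,K''\rho}G$. Moreover $|\ell_{\theta'}|\lesssim\rho^{2j+2}$ on the spectrum of $P_{v,K''\rho}G$. Lemma~\ref{loc}(a), along lines parallel to $(-\theta',1)$, now proves \eqref{step}.

\smallskip
\textsc{Step 2. Good planks.}
Fix a node $\theta$ of level $1$, and let $\tau$ run over its descendants of level $j_0$. For each $\tau$, tile $\R^d$ by translates $T$ of $U_\tau$, with centres $X_T$. Put
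\[
c_T=\sup_T|F_\tau|^2,\qquad w_T(X)=(1+\mu\|X-X_T\|_\tau)^{-d-1}.
\]
Let $s\ge R^{-10d}$ be a number, and let $E=\{|F_\theta|^2>s\}$. Call $T$ \emph{good} if $\int_Ew_T\le\mu^{d+1}|T|$, and \emph{bad} otherwise. Define
\[
\mathcal E=\sum_\tau\sum_{T\text{ good}}c_T|T|,\qquad s_\tau=sR^{-n}+\sum_{T\text{ good}}c_Tw_T.
\]
The sum $\mathcal E$ is finite, since $F_\tau\in L^2$ has compact spectrum. Each $s_\tau$ is moderate on $U_\tau$, and hence on $U_{\theta'}$ for every ancestor $\theta'$. Apply Lemma~\ref{loc}(a) to $F_\tau$ with $\Lambda\asymp1/\mu$, and then apply \eqref{step} $j_0-1$ times. We obtain
\[
\mathcal E\lessapprox\mu^{-d}I\Bigl(F_\theta,\sum_\tau s_\tau\Bigr)
\le\mu^{-d}\Bigl(\int_{E^c}|F_\theta|^2+\sum_\tau\int_Es_\tau\Bigr)
\lesssim\mu^{-d}I(F_\theta,s)+\mu\mathcal E.
\]
As $\mu$ is a fixed negative power of $R$, the last term can be absorbed. Thus
\begin{equation}\label{good}
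\mathcal E\lessapprox\mu^{-d}I(F_\theta,s).
\end{equation}

\smallskip
\textsc{Step 3. Restriction to $t=0$.}
Decompose the symbol $b(k,R(\xi-|k|))$ by a smooth partition of unity in $k/|k|$, adapted to the nodes of level $j_0$. Let $\kappa_\tau$ be the kernel of the piece belonging to $\tau$. It has bounded $L^1$ norm and decays rapidly in $\|\cdot\|_\tau$, and $\kappa_\tau*F=\kappa_\tau*F_\tau$. So $\mathcal BF$ is the sum, over the $O(\mu^{-C})$ choices of $\theta$, of the functions
\[
f(y)=\sum_\tau(\kappa_\tau*F_\tau)(y,0).
\]
Define $f_1$ in the same way, but with each $F_\tau$ set equal to $0$ on its bad tiles. The terms of $f_1$ have spectra in boundedly overlapping sectors. For fixed $k$, the symbol of $\kappa_\tau$ is supported in an interval of length $O(1/R)$ in $\xi$. Plancherel's theorem and the Cauchy--Schwarz inequality therefore give $R\|f_1\|_2^2\lesssim\mathcal E$.

Let $Y$ be the set of $y$ such that $(y,0)+U_\tau$ meets a bad tile of $\tau$, for some $\tau$. Outside $Y$ we have $f-f_1=O(R^{-J})$ for every $J$. On $Y$ we have
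\[
\sum_{i\ge0}2^{-i}\mathcal N_{2^i/\mu}1_E\gtrsim\mu^{d+1},
\]
so Lemma~\ref{plank} gives $R|Y|\lessapprox\mu^{-C}|E|$. Since $s|E|\le I(F_\theta,s)$, it follows from \eqref{good} that, for any ball $D\subset\R^n$ of radius $R^2$,
\[
R\int_D\min(|f|^2,s)\lessapprox\mu^{-C}I(F_\theta,s)+R^{-J}.
\]
Integrate against $s^{-3/2}\,ds$ over $s\ge R^{-10d}$. The integral of $\min(z^2,s)s^{-3/2}$ is at most $4z$, and is at least $2z$ when $z\ge R^{-5d}$. Hence $R\int_D|f|\lessapprox\mu^{-C}$. Summing over $\theta$, and taking $j_0$ arbitrarily large, we conclude that
\[
R\int_D|\mathcal BF|\lessapprox\|F\|_1.
\]

Finally, apply this to each $F\varphi_q$, where $q$ runs over cubes of side $R$ and $D$ is centred at the spatial part of the centre of $q$. The kernel of $\mathcal B$ is $O(R^C(1+|X|/R)^{-J})$ for every $J$. So the integral of $|\mathcal B(F\varphi_q)|$ outside $D$ is $O(R^{-1}\int|F||\varphi_q|^{1/2})$. Summation over $q$ proves the theorem.
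\end{proof}

\section{Stereographic Projection and the Wave Equation}\label{S7}

Let $B$ be the unit ball, and write $L=L(\P)$. Lift $p\in B$ to $(p,\sqrt{1-|p|^2})\in\Sigma_d$, and project stereographically from a point of the equator not in the image of $\P$. This maps $B$ to the half-space $\{(x,x_d)\in\R^n\times\R:x_d\ge0\}$. The signed measure defining $\Delta$ becomes $\nu=\nu_+-\nu_-$. Here $\nu_+$ consists of $N$ unit masses, and $\nu_-$ has density $cNx_d(1+|x|^2+x_d^2)^{-d-1}$.

Let $D(x,t)$ be the $\nu$-measure of the ball with centre $(x,0)$ and radius $t$. This ball is the image of a spherical cap with a centre $(\sigma,0)$ on the equator and angular radius
\[
\alpha=\arctan(|x|+t)-\arctan(|x|-t)\le2t.
\]
Thus $|D(x,t)|=|\Delta(\sigma,\cos\alpha)|$ almost everywhere. The correspondence is injective, and
\[
d\sigma\,d\alpha=2^d\bigl((1+(|x|+t)^2)(1+(|x|-t)^2)\bigr)^{-d/2}\,dx\,dt.
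\]
Since $|\Delta(\sigma,-r)|=|\Delta(-\sigma,r)|$ for almost all $(\sigma,r)$, we obtain, for every $T>0$,
\begin{equation}\label{D}
\int_0^T\int_{\R^n}|D(x,t)|(1+|x|+t)^{-2d}\,dx\,dt\lesssim TL.
\end{equation}

Fix an even Schwartz function $\phi\ge0$ on $\R$, with compact spectrum and with $\phi\ge1$ on $[-1,1]$. For $0<\delta<1$, put
\[
\Phi_\delta(x,x_d)=\phi(x_1/\delta)\cdots\phi(x_n/\delta)\,\phi(x_d/\sqrt\delta),\qquad g_\delta(y)=(\nu*\Phi_\delta)(y,0).
\]

\begin{lemma}\label{trace}
For every $\eps>0$ and every $J$,
\[
\int_{|y|\le2}|g_\delta(y)|\,dy\lesssim\delta^{(d-2)/2-\eps}L+\delta^JN.
\]
\end{lemma}

\begin{proof}
By Whitney's theorem on even functions \cite{Wh}, we can write $\widehat\phi(u)=\psi(u^2)$ with $\psi\in C_c^\infty(\R)$. With $\zeta=(k,k_d)$,
\[
g_\delta(y)=\delta^{d-1/2}\int\widehat\nu(\zeta)\prod_{i=1}^n\widehat\phi(\delta k_i)\,\psi\bigl(\delta(|\zeta|^2-|k|^2)\bigr)\,e(k\cdot y)\,d\zeta.
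\]
Split this smoothly into a piece with $|k|\lesssim\delta^{-1/2}$ and dyadic pieces $g^\Lambda$ with $|k|\asymp\Lambda$, where $2\delta^{-1/2}\le\Lambda\lesssim\delta^{-1}$. We shall use the identity
\begin{equation}\label{rad}
\int\mathcal K(|(x,0)-p|)\,d\nu(p)=-\int_0^\infty\mathcal K'(r)D(x,r)\,dr,
\end{equation}
valid for every radial Schwartz kernel.

The symbol of the first piece is $\delta^{d-1/2}$ times a smooth compactly supported function of $(\sqrt\delta k,\delta|\zeta|^2)$, with uniform bounds. Expand this function as a Fourier integral in its first variable. The piece becomes a superposition, over $z\in\R^n$, of the expressions \eqref{rad} at $x=y+\sqrt\delta z$, with
\[
|\mathcal K'(r)|\lesssim\delta^{d-1/2}\,\delta^{-(d+1)/2}(1+|z|+r/\sqrt\delta)^{-J}.
\]
By \eqref{D}, it contributes $O(\delta^{(d-1)/2}L)$.

For a dyadic piece, put $T=\delta\Lambda\lesssim1$ and $R=\Lambda T$. Let $m\in C_c^\infty(0,\infty)$ be such that $m(|\zeta|/\Lambda)=1$ on the support of its symbol, and define
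\[
F(x,t)=\int\widehat\nu(\zeta)\,m(|\zeta|/\Lambda)\,e(k\cdot x+|\zeta|t)\,d\zeta.
\]
This function has spectrum in the solid cone $|k|\le\xi$, with $\xi\asymp\Lambda$. If $w=T(\xi-|k|)$, then $\delta(\xi^2-|k|^2)=w(2|k|/\Lambda+w/R)$. Hence $g^\Lambda$ is $\delta^{d-1/2}$ times the restriction to $t=0$ of a multiplier $b(k/\Lambda,T(\xi-|k|))$ applied to $F$. We may cut $b$ off for $w\le-1$, and it then satisfies the conditions of Theorem~\ref{T3} uniformly.

Let $K_1$ be a large constant. Choose a Schwartz function $\varphi$ with compact spectrum such that $\varphi-1$ vanishes at the origin to a high order, depending on $\eps$ and $J$. Put
\[
F_1(x,t)=F(x,t)\,(1-e(K_1t/T))^d\,\varphi(\delta^\eps x,\delta^\eps t/T).
\]
The second factor only adds copies of $\widehat F$ shifted into the cone, beyond the support of the multiplier. So it does not change $g^\Lambda$. The third factor changes $g^\Lambda$ by $O(\delta^{J+1}N)$ on $|y|\le2$, since the kernel of the multiplier decays rapidly at scale $T$. Theorem~\ref{T3}, scaled by $\Lambda$, now gives
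\begin{equation}\label{gl}
\int_{|y|\le2}|g^\Lambda|\lesssim\delta^{d-1/2-\eps}\,T^{-1}\|F_1\|_1+\delta^{J+1}N.
\end{equation}

For fixed $t$, the function $F$ has the form \eqref{rad}. The standard stationary phase bound for the wave kernel is
\[
|\mathcal K'(r)|\lesssim\Lambda^{d+1}(1+\Lambda|t|)^{-(d-1)/2}(1+\Lambda|r-|t||)^{-J'}
\]
for every $J'$. Also
\[
(1+\Lambda|t|)^{-(d-1)/2}\,|1-e(K_1t/T)|^d\lesssim R^{-(d-1)/2}.
\]
Integrating in $t$ and then applying \eqref{D} dyadically in $r$, we find that
\[
\|F_1\|_1\lesssim\Lambda^dR^{-(d-1)/2}\iint\frac{|D(x,r)|\,dx\,dr}{(1+\delta^\eps|x|+\delta^\eps r/T)^{4d}}
\lesssim\delta^{-C\eps}\Lambda^dR^{-(d-1)/2}\,TL.
\]
Since $R=\delta\Lambda^2$, the first term in \eqref{gl} is $O(\delta^{d/2-C\eps}\Lambda L)$. Sum over $\Lambda\lesssim1/\delta$ and rename $\eps$.
\end{proof}

We can now prove Theorem~\ref{T2}. Put $\delta_0=N^{-1/d}$, and suppose that
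\[
L\le\delta_0^{-(d-2)/2+\kappa}
\]
for some fixed $\kappa>0$ and some large $N$. We shall reach a contradiction.

For $|y|\le2$ and small $\delta$, we have $(\nu_-*\Phi_\delta)(y,0)\asymp N\delta^d$. Lemma~\ref{trace} with $\delta=\delta_0$ therefore gives
\[
\int_{|y|\le2}(\nu_+*\Phi_{\delta_0})(y,0)\,dy\lesssim1.
\]
Each point with $|x|\le3/2$ and $x_d\le\sqrt{\delta_0}$ contributes $\gtrsim\delta_0^n$ to this integral. So there are $O(\delta_0^{-n})$ such points.

Now take $\delta=\delta_0^{1+\gamma}$, where $\gamma=\kappa/(2d)$. Discard from the ball $|y|\le1$ all $y$ within distance $\delta_0^{1+\gamma/2}$ of the $x$-coordinate of one of these points. The discarded set has measure $O(\delta_0^{n\gamma/2})$, which tends to $0$. For the remaining $y$, the rapid decay of $\phi$ shows that $(\nu_+*\Phi_\delta)(y,0)=O(N^{-1})$, whereas $(\nu_-*\Phi_\delta)(y,0)\asymp\delta_0^{\kappa/2}$. We may assume that $\kappa<1$, so that the second quantity dominates. Lemma~\ref{trace}, with $\eps$ small and $J$ large, then yields
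\[
\delta_0^{\kappa/2}\lesssim\int_{|y|\le1}|g_\delta|\lesssim\delta^{(d-2)/2-\eps}L+\delta^JN\lesssim\delta_0^{3\kappa/4}.
\]
This is impossible for large $N$.

For bounded $N$, it is enough to note that $L\ge c_d>0$. Indeed, by continuity one can choose $r\in[0,1]$ so that $N|B|^{-1}|S_{\sigma,r}|$, which does not depend on $\sigma$, is half an odd integer. Then $|\Delta(\sigma,r)|\ge\frac12$ for every $\sigma$. Theorem~\ref{T2} follows.

\end{document}
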